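\documentclass[12pt,reqno]{amsart}
\usepackage[left=1in,right=1in,top=1.1in,bottom=1.1in]{geometry}
\usepackage{amssymb,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{Def}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cd}{\mathcal{D}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\cn}{\mathcal{N}}
\newcommand{\cv}{\mathcal{V}}
\newcommand{\cw}{\mathcal{W}}
\newcommand{\ep}{\varepsilon}
\newcommand{\1}{\mathbf{1}}
\newcommand{\dtv}{d_{\mathrm{TV}}}

\begin{document}

\title[Incompressible fBm driven SDEs]{Euler scheme for incompressible SDEs driven\\ by fractional Brownian motions:\\ H\"older coefficients and convergence in law}
\author{Claude}
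\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider differential equations driven by a fractional Brownian motion with Hurst parameter $1/4<H<1/2$, whose vector fields are uniformly elliptic, divergence free and only $\gamma$-H\"older continuous. Rough paths theory gives no meaning to such equations, even for Lipschitz fields. We prove that they have a canonical solution in law as soon as $\gamma>\frac1{2H}-1$, and that this threshold is sharp. An explicit Euler type scheme converges to this solution in total variation, at any order below $H(1+\gamma)-\frac12$. The proof realizes the scheme as a component of a reversible Markov chain, and replaces estimates on the Jacobian by an entropy inequality.
\end{abstract}

\keywords{Rough paths, Fractional Brownian motion, Euler scheme, Weak solutions, Time reversal, Entropy, Total variation.}

\maketitle

\section{Introduction}

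Let $x$ be a $d$-dimensional fractional Brownian motion (fBm) with Hurst parameter $\frac14<H<\frac12$. We study the law of the $\R^m$-valued solution to
\begin{equation}\label{e.sde}
dy_t=V(y_t)\,dx_t,\qquad y_0=a,\qquad t\in[0,1],
\end{equation}
where the columns $V_1,\dots,V_d$ of $V$ are vector fields on $\R^m$. For smooth $V$, equation \eqref{e.sde} has a unique solution in the rough paths sense \cite{CQ,FV}. That theory asks for more than $\frac1H$ derivatives to get uniqueness, and for more than $\frac1H-1$ to get existence \cite{D,FV}. In particular it does not cover Lipschitz coefficients.

The numerical analysis of \eqref{e.sde} has the same limitation. Schemes which use only the increments of $x$ converge strongly at order $2H-\frac12$ when $V$ is smooth \cite{DNT,FR,LT}. Le\'on, Liu and Tindel \cite{LLT} proved that the weak error of a modified Euler scheme is $O(n^{1-4H+\ep})$, for $H>\frac13$ and for coefficients and test functions in $C_b^4$. They linearize the error, and then bound Jacobians and Malliavin derivatives by extending the greedy sequence method of \cite{CLL}. No such linearization exists when $V$ is not differentiable. Yet the law of an elliptic diffusion driven by a Brownian motion is stable under far weaker assumptions than its paths. We show that this remains true for a fBm when the vector fields are divergence free, and we find the exact H\"older exponent that is needed.

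For $\gamma\in(0,1)$ and $\Lambda\ge1$, let $\cv(\gamma,\Lambda)$ be the set of maps $V:\R^m\to\R^{m\times d}$ such that
\begin{equation}\label{e.class}
|V|\le\Lambda,\qquad |V(y)-V(y')|\le\Lambda|y-y'|^\gamma,\qquad VV^\top\ge\Lambda^{-2}I,\qquad \operatorname{div}V_j=0 .
\end{equation}
The last condition is required for each $j$, in the sense of distributions. We set
\[
\cv^\infty(\gamma,\Lambda)=\cv(\gamma,\Lambda)\cap C_b^\infty,\qquad\qquad \gamma_H=\frac1{2H}-1\in(0,1).
\]

Our scheme is the simplified Euler scheme of \cite{DNT,FR}, applied to mollified coefficients. Fix a smooth probability density $\varphi$ supported in the unit ball, an exponent $\beta\in(0,H)$ and an integer $q$. Let $V^{[n]}$ be the convolution of $V$ with $n^{\beta m}\varphi(n^\beta\cdot)$. Write $t_k=k/n$ and $\delta x_{st}=x_t-x_s$. Starting from $y_0^n=a$, we define
\begin{equation}\label{e.euler}
y^n_{t_{k+1}}=y^n_{t_k}+\sum_{l=1}^q\frac1{l!}\Big[\big(V^{[n]}\delta x_{t_kt_{k+1}}\cdot\nabla\big)^l\,\mathrm{Id}\Big](y^n_{t_k}).
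\end{equation}

There are three reasons to look at the class \eqref{e.class}.
\begin{enumerate}[wide,labelindent=0pt,label=(\roman*)]
\item Divergence free noise fields drive the rough models of incompressible fluids \cite{CHLN}. If $U$ is any finite family of bounded, $\gamma$-H\"older, divergence free fields and $\kappa>0$, then $V=(\kappa I,U)$ satisfies \eqref{e.class} for some $\Lambda$.
\item For $H=\frac12$, the Stratonovich equation \eqref{e.sde} with divergence free fields has generator $\frac12\operatorname{div}(VV^\top\nabla)$. We are thus considering the fractional analogue of symmetric diffusions with irregular coefficients.
\item Matsuda and Mayorcas \cite{MM} ask which assumptions on $V$ give uniqueness in law for \eqref{e.sde}. They also raise the question of stability with respect to $a$ and $V$.
\end{enumerate}

To state our main result, put $\cd_j=2^{-j}\mathbb Z\cap[0,1]$. For $s\le t$ in $\cd_j$, consider the trapezoidal sums
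\begin{equation}\label{e.trap}
A^j_{st}=\sum_{u\in\cd_j\cap[s,t)}\frac{V(y_u)+V(y_{u+2^{-j}})}2\,\delta x_{u,u+2^{-j}} .
\end{equation}

\begin{thm}\label{t.main}
Let $\frac14<H<\frac12$ and $\gamma_H<\gamma<1$. Let $V\in\cv(\gamma,\Lambda)$ and $a\in\R^m$.
\begin{enumerate}[wide,labelindent=0pt,label=\textup{(\roman*)}]
\item There is a probability measure $\PP^{a,V}$ on $C([0,1];\R^m\times\R^d)$ with the following property. Suppose that $a^{(k)}\to a$ and $V^{(k)}\to V$ uniformly, where $V^{(k)}\in\cv^\infty(\gamma,\Lambda')$ for some fixed $\Lambda'$. Let $y^{(k)}$ be the corresponding rough paths solutions. Then the law of $(y^{(k)},x)$ converges weakly to $\PP^{a,V}$.

\item Let $(y,x)$ have law $\PP^{a,V}$. Then $x$ is a fBm, and $y$ is H\"older continuous of every order less than $H$. For each $t$, the path $y|_{[0,t]}$ is conditionally independent of $x$ given $x|_{[0,t]}$. Moreover $y$ solves \eqref{e.sde} in the Stratonovich sense:
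\[
\lim_{j\to\infty}\ \max_{t\in\cd_j}\big|y_t-a-A^j_{0t}\big|=0\qquad\text{almost surely.}
\]

\item Let $0<\alpha<H(1+\gamma)-\frac12$. Choose $\beta$ and $q$ such that
\begin{equation}\label{e.param}
\beta<H,\qquad \beta(1+\gamma)>\alpha+\frac12,\qquad q>1+\frac2{H-\beta}.
\end{equation}
Then for every bounded measurable $f$ and every $n\ge1$,
\[
\big|\E f(y_1^n)-\E f(y_1)\big|\le \frac{C\|f\|_\infty}{n^{\alpha}} .
\]

\item If $y'$ is the solution with data $a'\in\R^m$ and $V'\in\cv(\gamma,\Lambda)$, then
\[
\big|\E f(y_1)-\E f(y_1')\big|\le C\|f\|_\infty\Big(|a-a'|^{\frac1{1+\gamma}}+\|V-V'\|_\infty^{\frac1\gamma}\Big)^{\alpha/H}.
\]
\end{enumerate}
The constant $C$ depends only on $H,\gamma,\Lambda,m,d,\alpha,\beta,q$ and $\varphi$.
\end{thm}

The mollifications of $V$ form an admissible sequence in (i), so $\PP^{a,V}$ is uniquely determined. For smooth $V$ it is the law of the rough paths solution together with $x$. Our second result shows that (i) fails for every $\gamma\le\gamma_H$, already at $V=I$.

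\begin{thm}\label{t.sharp}
Let $\frac14<H<\frac12$ and $m=d=2$. There are $V^{(k)}\in C_b^\infty$ with divergence free columns such that $\|V^{(k)}-I\|_{C_b^{\gamma_H}}\to0$, while the solutions started from $0$ are such that no subsequence of $(y_1^{(k)})$ is tight.
\end{thm}

As far as we know, Theorem \ref{t.main} is the first construction of solutions with $H<\frac12$ for a class of non-commuting vector fields which are not Lipschitz. Let us compare it with the closest results.
\begin{enumerate}[wide,labelindent=0pt,label=(\alph*)]
\item For $H\in(\frac13,\frac12]$ and elliptic $V$, pathwise uniqueness is proved in \cite{MM} when $V$ has more than $\frac1H-1=2\gamma_H+1$ derivatives. That conclusion is stronger than ours and needs no incompressibility. Our exponent is smaller by more than a full derivative, and it tends to $0$ as $H\uparrow\frac12$. In works such as \cite{DGLL} it is the drift which is irregular, while $V$ is several times differentiable.
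\item The exponent $\gamma_H$ appears in the work of Matsuda and Perkowski \cite{MP}, who construct Stratonovich integrals $\int g(x)\circ dx$ for H\"older functions $g$. There the integrand is an explicit function of the Gaussian process.
\item For Brownian motion, weak rates with measurable test functions go back to Bally and Talay \cite{BT}. The stability of symmetric diffusions with irregular coefficients is studied by analytic methods in \cite{CHQZ}.
\item As $\gamma\uparrow1$, the order in (iii) approaches $2H-\frac12$. This is half of the order obtained in \cite{LLT} for $C_b^4$ data and $H>\frac13$. We do not claim that the order in (iii) is optimal; it is the threshold $\gamma_H$ which is sharp.
\end{enumerate}
We do not consider a drift. We also stress that uniqueness refers to the limit in (i). We do not prove that every process with the properties in (ii) has law $\PP^{a,V}$.

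Here is the idea of the proof. Freezing the coefficient over an interval of length $h$ creates an error of order $h^{H(1+\gamma)}$. To add up such errors pathwise, one needs $H(1+\gamma)>1$, together with a bound on their amplification by the flow. Our main tool, Theorem \ref{t.comp}, concerns elliptic schemes which preserve volume and are symmetric in time. It says that local errors of size $\eta$ at each step change the law by at most $\eta h^{-1/2}$, up to logarithms. It involves no bound on the flow. The resulting condition $H(1+\gamma)>\frac12$ is exactly $\gamma>\gamma_H$.

To prove this we write $x$ as a superposition of \emph{independent} stationary Ornstein--Uhlenbeck processes. This is a variant of the Markovian lift of Carmona and Coutin \cite{CC}, in which one Brownian motion drives all the factors. It is possible because $H<\frac12$, and it is a probabilistic form of the reflection positivity studied in \cite{JNO}. The scheme and the factors then form a reversible Markov chain. The difference between two schemes becomes a difference of Dirichlet forms, which we control by a variance on the side of the test function and by an entropy on the side of the density. Several ingredients are borrowed. The use of entropy goes back to Nash \cite{Nash}, and our gradient bound is a formula of Bismut type. Maximal functions are used along volume preserving maps as in \cite{CDL}. Tightness combines the decomposition of Lyons and Zheng \cite{LZ,Ta} with a dyadic argument in the spirit of stochastic sewing \cite{Le}.

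Section \ref{s.prelim} introduces the lift and a class of schemes. The comparison theorem is proved in Section \ref{s.comp}. In Section \ref{s.weak} we deduce Theorem \ref{t.main}, and then prove Theorem \ref{t.sharp}.

\begin{notation}
We write $\dtv(X,X')=\sup_{|f|\le1}|\E f(X)-\E f(X')|$. This quantity is lower semicontinuous under convergence in law. We denote by $\theta_sx=(\delta x_{st})_{t\in[s,1]}$ the noise after time $s$, and by $\|\cdot\|_\beta$ the $\beta$-H\"older seminorm on $[0,1]$. For a matrix $M$ of full row rank, $M^+=M^\top(MM^\top)^{-1}$. The time one flow of a vector field $U$ is written $e^U$. Constants $c,C$ may vary between occurrences, and do not depend on the step size.
\end{notation}

\section{Preliminary results}\label{s.prelim}

\subsection{Rough differential equations}
Let $V\in C_b^\infty$. We use the following facts about the solution $y$ of \eqref{e.sde}; see \cite{CQ} and \cite[Chapters 10 and 15]{FV}.
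\begin{enumerate}[wide,labelindent=0pt,label=(R\arabic*)]
\item For $s\le t$, the value $y_t$ is a measurable function of $y_s$ and of the increments of $x$ on $[s,t]$, given by the same equation started at time $s$. For $\frac14<\beta<H$, almost surely $\|y\|_\beta<\infty$ and $\sup_{s<t}(t-s)^{-2\beta}|\delta y_{st}-V(y_s)\delta x_{st}|<\infty$.
\item Let $x^n$ be the linear interpolation of $x$ on the grid $(t_k)$, and let $U^n\to V$ in $C_b^l$ for every $l$. Then the solutions of the ordinary equations with coefficient $U^n$, driver $x^n$ and initial point $a$ converge to $y$ uniformly, in probability.
\end{enumerate}
These facts extend, by concatenation, to coefficients which are piecewise constant in time. We also need an inequality from real analysis.

\begin{lemma}\label{l.max}
If $w\in H^1(\R^m)$ and the maps $\psi,\psi'$ preserve Lebesgue measure, then
\[
\|w\circ\psi-w\circ\psi'\|_{L^2}\le C\|\psi-\psi'\|_\infty\|\nabla w\|_{L^2}.
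\]
\end{lemma}

\begin{proof}
Let $g$ be the maximal function of $|\nabla w|$. For $y,y'$ outside a null set one has $|w(y)-w(y')|\le C|y-y'|(g(y)+g(y'))$; see \cite{Ha}. Now use $\|g\circ\psi\|_{L^2}=\|g\|_{L^2}\le C\|\nabla w\|_{L^2}$, and likewise for $\psi'$.
\end{proof}

\subsection{A reversible lift of the fBm}
Let $W$ be an $\R^d$-valued white noise on $\R\times(0,\infty)$, and let $\cf_t$ be generated by its restriction to $(-\infty,t]\times(0,\infty)$. For $g\in L^2(0,\infty)$ set
\[
Z_t(g)=\int_{-\infty}^t\int_0^\infty g(\lambda)\sqrt{2\lambda}\,e^{-\lambda(t-s)}\,W(ds,d\lambda).
\]
The covariance of this centered Gaussian family is
\begin{equation}\label{e.cov}
\E[Z_t(g)\otimes Z_s(g')]=\Big(\int_0^\infty e^{-\lambda|t-s|}g(\lambda)g'(\lambda)\,d\lambda\Big)I .
\end{equation}
We identify $Z_t$ with the sequence of its values on an orthonormal basis, and call $\mu$ its law, which does not depend on $t$. Define $g_H>0$ by $g_H(\lambda)^2=\frac{H}{\Gamma(1-2H)}\lambda^{-1-2H}$. Then $2\int_0^\infty(1-e^{-\lambda|t|})g_H^2\,d\lambda=|t|^{2H}$. Hence the $L^2$ limit
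\[
x_t=\lim_{\epsilon\to0}\,(Z_t-Z_0)(g_H\1_{(\epsilon,\infty)})
\]
exists and is a fBm. From now on $x$ is a continuous version of this process. We write $\E_z$ for the conditional expectation given $Z_0=z$. Statements involving $z$ are meant for $\mu$-almost every $z$.

\begin{lemma}\label{l.lift}
\textup{(a)} Given $\cf_t$, the process $(Z_{t+s},\delta x_{t,t+s})_{s\ge0}$ has the law of $(Z_s,x_s)_{s\ge0}$ under $\E_{Z_t}$.

\noindent\textup{(b)} For each $t$, the process $(Z_{t-s},x_{t-s}-x_t)_{s\in\R}$ has the same law as $(Z_s,x_s)_{s\in\R}$.

\noindent\textup{(c)} For $h\in(0,1]$ there are $\R^d$-valued Wiener integrals $\xi,\zeta$, independent of $\cf_0$, such that $\xi$ is $\cf_h$-measurable and
\[
\E|\xi|^2\le\frac Ch,\qquad \E|\zeta|^2\le C,\qquad \E[x_t\otimes(\xi+\zeta)]=\min(t/h,1)\,I\quad\text{for }t\in[0,1].
\]
\end{lemma}

\begin{proof}
The differences $Z_{t+s}(g)-Z_t(e^{-\lambda s}g)$ and $\delta x_{t,t+s}-Z_t((e^{-\lambda s}-1)g_H)$ are integrals against $W$ over $(t,t+s]$, with kernels depending only on the time elapsed since $t$. This gives (a). Item (b) holds because \eqref{e.cov} is invariant under translations and reflections of time. For (c), let $\ell(s)=\min(s/h,1)$ and
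\[
k(s,\lambda)=\frac{\ell'(s)+\lambda\ell(s)}{g_H(\lambda)\sqrt{2\lambda}}\,\1_{[1,2]}(\lambda).
\]
Let $\xi$ and $\zeta$ be the integrals of $k$ against $W$ over $s\in(0,h]$ and $s\in(h,1]$ respectively. The variance bounds are clear. The covariance with $x_t$ is $I$ times
$\int_1^2\int_0^te^{-\lambda(t-s)}(\ell'+\lambda\ell)\,ds\,d\lambda=\ell(t)$.
\end{proof}

\subsection{Schemes}\label{s.schemes}
Let $h>0$ be small and put $L=\log(1/h)$. We call $[kh,(k+1)h]$ the $k$th cell, and we denote by $\omega^k\in(\R^d)^4$ the increments of $x$ over its four quarters. For $\omega=(\omega_1,\dots,\omega_4)$ we set
\[
D=\frac14\sum_{i=1}^4\nabla_{\omega_i},\qquad G=\{\omega:|\omega|\le2Lh^H\}.
\]
Fix a smooth function $\chi$ with values in $[0,1]$, supported in $G$, equal to $1$ for $|\omega|\le Lh^H$, and such that $|\nabla\chi|\le Ch^{-H}$. Inside expectations $\chi$ stands for $\chi(\omega^0)$. By the Gaussian tail bound,
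\begin{equation}\label{e.bad}
\PP(\chi\ne1)\le Ch^4 .
\end{equation}

A \emph{step} is a smooth map $\Phi:(\R^d)^4\times\R^m\to\R^m$ whose first derivatives grow at most exponentially in $|\omega|$, uniformly in $y$. A \emph{scheme} is a recursion
\[
y_{k+1}=\Phi_k(\omega^k,y_k),\qquad 0\le k<N,\qquad Nh\le1 .
\]

\begin{Def}\label{d.step}
Fix $K\ge1$. Below $\partial$ denotes differentiation in $(\omega,y)$.
\begin{enumerate}[wide,labelindent=0pt,label=\textup{(\roman*)}]
\item A step $\Phi$ is \emph{regular} if on $G\times\R^m$
\[
|\partial\Phi|\le K,\qquad|\partial^2\Phi|\le Kh^{-1/2},\qquad D\Phi(D\Phi)^\top\ge K^{-2}I .
\]
\item It is \emph{reversible} if $\Phi(\omega,\cdot)=\psi_{\omega_3,\omega_4}\circ\psi_{\omega_1,\omega_2}$ for a family of volume preserving diffeomorphisms satisfying
\[
\psi_{-\omega_2,-\omega_1}=\psi_{\omega_1,\omega_2}^{-1},\qquad|\psi_{\omega_1,\omega_2}(y)-y|\le K(|\omega_1|+|\omega_2|).
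\]
\item Two steps $\Phi,\Phi'$ are \emph{$\ep$-close} if on $G\times\R^m$
\[
|\Phi-\Phi'|\le\ep h^{1/2},\qquad|D\Phi-D\Phi'|\le\ep .
\]
\end{enumerate}
\end{Def}

\section{Comparison of reversible schemes}\label{s.comp}

In this section constants depend only on $H,m,d$ and $K$. We estimate the total variation distance between variables of the form $(y_N,\theta_{Nh}x)$. By density, it is enough to use test functions $f$ with $|f|\le1$ which are smooth, compactly supported functions of $y_N$ and of finitely many increments of $x$ in $[Nh,1]$.

\subsection{Integration by parts on one cell}
Let $F$ be a bounded $C^1$ function of $\omega^0$ and of finitely many increments of $x$ in $[h,1]$, with derivatives of at most exponential growth. Let $b=b(\omega^0)$ be $\R^d$-valued, smooth and supported in $G$. Given $Z_0$, the arguments of $F$ and the centered vector $\xi+\zeta$ are jointly Gaussian. By Lemma \ref{l.lift}(c), the covariance of $\xi+\zeta$ with each $\omega_i^0$ is $I/4$, and its covariance with the later increments is zero. Gaussian integration by parts therefore gives
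\begin{equation}\label{e.ibp}
\E_z[DF\cdot b]=\E_z[F\,\cw_b],\qquad\text{where}\quad \cw_b=b\cdot(\xi+\zeta)-D\cdot b .
\end{equation}
In particular $\E_z\cw_b=0$. Our first application allows us to change a single step.

\begin{lemma}\label{l.one}
Consider two schemes with the same initial condition, independent of $W$. Suppose that they differ at only one index $k$, and that $\Phi_k,\Phi_k'$ are regular and $\ep$-close. Then
\[
\dtv\big((y_N,\theta_{Nh}x),(y_N',\theta_{Nh}x)\big)\le C(\ep+h^4).
\]
\end{lemma}

\begin{proof}
We may assume $\ep\le1/(2K)$. Then $\Phi^\tau=(1-\tau)\Phi_k+\tau\Phi_k'$ is regular with constant $2K$ for all $\tau\in[0,1]$. Condition on $\cf_{kh}$ and on the initial point, and shift time by Lemma \ref{l.lift}(a). Let $F^\tau$ be the value of the test function when the step $\Phi^\tau$ is used. It depends on $\tau$ and $\omega^0$ only through $\Phi^\tau(\omega^0,y_k)$. Hence
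\[
\chi\,\partial_\tau F^\tau=DF^\tau\cdot b,\qquad\text{with}\quad b=\chi\,(D\Phi^\tau)^+(\Phi_k'-\Phi_k).
\]
We have $|b|\le C\ep h^{1/2}$ and $|Db|\le C\ep$. So \eqref{e.ibp} yields $|\partial_\tau\E_z[\chi F^\tau]|\le\E_z|\cw_b|\le C\ep$. Integrate in $\tau$, average over the conditioning, and remove $\chi$ by \eqref{e.bad}.
\end{proof}

The second application bounds a spatial gradient by a martingale increment. Put
\[
\zeta^*=|\zeta|+|\xi|\1_{\{|\xi|>Lh^{-1/2}\}} .
\]
This variable is independent of $\cf_0$, and $\E(\zeta^*)^2\le C$.

\begin{lemma}\label{l.grad}
Let $F=F(y)$ be a test function evaluated at the end of a scheme which starts from $y$ and whose first step is regular. Set $p=\E[F|\cf_h]$ and $g(y,z)=\E_z[\chi^2F]$. Then $g$ is $C^1$ in $y$, and for every $\kappa\in\R$,
\begin{equation}\label{e.grad}
|\nabla g(y,z)|\le CLh^{-1/2}\,\E_z\big[\chi|p-\kappa|\big]+C\,\E_z\big[\chi|F-\kappa|\zeta^*\big].
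\end{equation}
The same holds if the steps are drawn from finite sets, independently of each other and of $W$, with the first draw included in $\cf_h$.
\end{lemma}

\begin{proof}
Let $\Phi$ be the first step. Then $\chi^2\partial_{y_i}F=DF\cdot b$ for $b=\chi^2(D\Phi)^+\partial_{y_i}\Phi$. Moreover $|b|\le C\chi$ and $|Db|\le Ch^{-1/2}\chi$. By \eqref{e.ibp}, averaged over the draws if there are any,
\[
\partial_{y_i}g=\E_z[(F-\kappa)\cw_b].
\]
Let $\cw'=b\cdot\xi\1_{\{|\xi|\le Lh^{-1/2}\}}-D\cdot b$. This variable is $\cf_h$-measurable and bounded by $CLh^{-1/2}\chi$, while $|\cw_b-\cw'|\le C\chi\zeta^*$. In the term containing $\cw'$ we may replace $F$ by $p$, and \eqref{e.grad} follows.
\end{proof}

The bound \eqref{e.grad} is homogeneous, so the normalization $|f|\le1$ plays no role in it.

\subsection{The comparison theorem}
The following result is the core of the paper.

\begin{thm}\label{t.comp}
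Let $h\le\ep\le1$. Consider two schemes whose steps are all regular and reversible. Suppose that $\Phi_k$ and $\Phi_k'$ are $\ep$-close for every $k$, and that the initial points are deterministic with $|y_0-y_0'|\le\ep h^{1/2}$. Then
\[
\dtv\big((y_N,\theta_{Nh}x),(y_N',\theta_{Nh}x)\big)\le C\ep L^4 .
\]
\end{thm}

\begin{proof}
\noindent\emph{Step 1: Reduction.}
By Lemma \ref{l.one} we may assume, at a cost $C\ep$, that $\Phi_0'=\Phi_0$ and $\Phi'_{N-1}=\Phi_{N-1}$. Moving the initial point by $O(\ep h^{1/2})$ amounts to composing $\Phi_0$ with a translation, and this gives a regular step which is $C\ep$-close to $\Phi_0$. So we may also assume that both schemes start from the same random point, independent of $W$. We take it with a smooth density $\rho\le Ch^{-3m/2}$, supported in a ball of radius $h^{3/2}$ whose center we call $a$.

\smallskip\noindent\emph{Step 2: Symmetric operators.}
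Let $\pi(dy,dz)=dy\,\mu(dz)$, and write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the pairing and the $L^2$ norm with respect to $\pi$. For a reversible step define
\[
T_\Phi w(y,z)=\E_z\big[w(\Phi(\omega^0,y),Z_h)\big],\qquad Sw(y,z)=\E_z\big[w(\psi_{\omega^0_1,\omega^0_2}(y),Z_{h/2})\big].
\]
Lemma \ref{l.lift}(a) gives $T_\Phi=S^2$. A volume preserving change of variable gives
\[
\langle v,Sw\rangle=\E\int v\big(\psi_{-\omega^0_2,-\omega^0_1}(y),Z_0\big)\,w(y,Z_{h/2})\,dy .
\]
By Lemma \ref{l.lift}(b), $(Z_{h/2},-\omega_2^0,-\omega_1^0,Z_0)$ has the law of $(Z_0,\omega_1^0,\omega_2^0,Z_{h/2})$. So the right side equals $\langle Sv,w\rangle$. Thus $T_\Phi$ is a symmetric Markov operator with $0\le T_\Phi\le1$ on $L^2(\pi)$, and the same holds for convex combinations of such operators.

For such an operator $T$, let $\|\cdot\|_T$ be the $L^2$ norm under the measure $\pi(dX_0)T(X_0,dX_1)$. Since $1-T\le1-T^2$, for all $w,g\in L^2(\pi)$ we have
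\begin{equation}\label{e.dir}
\|w(X_1)-w(X_0)\|_T^2=2\langle w,(1-T)w\rangle\le2\langle w,(1-T^2)w\rangle\le2\|w(X_1)-g(X_0)\|_T^2 .
\end{equation}
Indeed, the last norm is smallest for $g=Tw$, where its square equals $\langle w,(1-T^2)w\rangle$.

Fix $\tau\in[0,1]$. Consider the scheme which, independently in each cell, uses $\Phi_k'$ with probability $\tau$ and $\Phi_k$ otherwise. The chain $(y_k,Z_{kh})$ has transition operators $T_k=(1-\tau)T_{\Phi_k}+\tau T_{\Phi_k'}$. Fix a test function $f$, and let $u_N(y,z)$ be the expectation of $f(y,\theta_{Nh}x)$ given $Z_{Nh}=z$. Define
\[
u_k=T_ku_{k+1},\qquad v_0(y,z)=\rho(y),\qquad v_{k+1}=T_kv_k .
\]
Then $|u_k|\le1$, and by symmetry $v_k\pi$ is the law of $(y_k,Z_{kh})$. The expectation $\Theta(\tau)=\langle v_0,u_0\rangle$ of $f$ satisfies
\begin{equation}\label{e.theta}
\Theta'(\tau)=\sum_{k=1}^{N-2}I_k,\qquad I_k=\big\langle v_k,(T_{\Phi_k'}-T_{\Phi_k})u_{k+1}\big\rangle .
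\end{equation}
We shall prove that $|\Theta'(\tau)|\le C\ep L^4$. Exchanging the two schemes if needed, we assume $\tau\le\frac12$.

Note that $v_k=T_{k-1}\cdots T_0\rho$ is itself of the form $\E_z[F(y)]$. Here $F$ is $\rho$ evaluated at the end of the scheme which starts from $y$ and uses the steps of index $k-1,\dots,0$, in this order. As these steps preserve volume,
\begin{equation}\label{e.mass}
\int F(y)\,dy=1\quad\text{for every realization},\qquad\text{and}\qquad\int v_k(y,z)\,dy=1 .
\end{equation}

\smallskip\noindent\emph{Step 3: Variance and entropy.}
Put $r_k=\sqrt{v_k}$ and
\[
s_k=\big\|r_k(X_0)\big(u_{k+1}(X_1)-u_k(X_0)\big)\big\|_{T_k}^2,\qquad e_k=\int v_k\log v_k\,d\pi-\int v_{k+1}\log v_{k+1}\,d\pi .
\]
Since $s_k=\langle v_{k+1},u_{k+1}^2\rangle-\langle v_k,u_k^2\rangle$, we have $\sum_ks_k\le1$.

The functions $v_k$ are bounded by $Ch^{-3m/2}$, so their entropies are at most $CL$. For a lower bound, note that $\E|y_k-a|\le C/h$ by Definition \ref{d.step}(ii). The relative entropy of $v_k$ with respect to the probability density $ch^me^{-h|y-a|}$ is nonnegative, which gives $\int v_k\log v_k\,d\pi\ge-CL$. Hence
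\begin{equation}\label{e.budget}
\sum_k(s_k+e_k)\le CL .
\end{equation}
Apply the inequality $(\sqrt p-\sqrt{p'})^2\le p\log(p/p')-p+p'$ to $p=v_k(X_1)$ and to its conditional mean $p'=v_{k+1}(X_0)$. This proves the first of the following bounds. The second follows from \eqref{e.dir}, and the third from the triangle inequality:
\begin{equation}\label{e.hell}
\|r_k(X_1)-r_{k+1}(X_0)\|_{T_k}^2\le e_k,\quad\|r_k(X_1)-r_k(X_0)\|_{T_k}^2\le2e_k,\quad\|r_{k+1}-r_k\|^2\le6e_k .
\end{equation}
Next we use \eqref{e.dir} with $w=r_ku_{k+1}$ and $g=r_ku_k$. We have
\[
w(X_1)-g(X_0)=\big(r_k(X_1)-r_k(X_0)\big)u_{k+1}(X_1)+r_k(X_0)\big(u_{k+1}(X_1)-u_k(X_0)\big),
\]
and therefore
\begin{equation}\label{e.prod}
\big\|(r_ku_{k+1})(X_1)-(r_ku_{k+1})(X_0)\big\|_{T_k}^2\le C(e_k+s_k).
\end{equation}

\smallskip\noindent\emph{Step 4: Gradient estimates.}
We truncate the first transition in the definitions of $u_k$ and $v_k$. Namely, set
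\[
\tilde u_k(y,z)=\E_z[\chi^2u_{k+1}(X_1)],\qquad\tilde v_k(y,z)=\E_z[\chi^2v_{k-1}(X_1)],\qquad\tilde r_k=\sqrt{\tilde v_k}.
\]
Here $X_1$ is obtained from $X_0=(y,z)$ by the random step of index $k$ in the first formula, and of index $k-1$ in the second. Then $0\le\tilde v_k\le v_k$, and \eqref{e.bad} and \eqref{e.mass} give
\begin{equation}\label{e.trunc}
|u_k-\tilde u_k|\le\E_z[1-\chi^2],\qquad\|r_k-\tilde r_k\|^2\le\int(v_k-\tilde v_k)\,d\pi=\E[1-\chi^2]\le Ch^4 .
\end{equation}

Lemma \ref{l.grad} with $\kappa=u_k(y,z)$ yields
\[
|\nabla\tilde u_k|\le CLh^{-1/2}\big(\E_z|u_{k+1}(X_1)-u_k(X_0)|^2\big)^{1/2}+C .
\]
Consequently, for $k<N$,
\begin{equation}\label{e.gu}
\|\nabla\tilde u_k\|_\infty\le CLh^{-1/2},\qquad h\|r_k\nabla\tilde u_k\|^2\le CL^2(s_k+h).
\end{equation}

For $\tilde v_k$ we apply the same lemma with $F$ as in \eqref{e.mass}, $p=v_{k-1}(X_1)$ and $\kappa=\tilde v_k(y,z)$. Since $\E_z[\chi^2F]=\E_z[\chi^2p]=\kappa$, the Cauchy--Schwarz inequality gives
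\begin{align*}
\E_z\big[\chi|p-\kappa|\big]&\le2\sqrt\kappa\,\big(\E_z|\sqrt p-\sqrt\kappa|^2\big)^{1/2},\\
\E_z\big[\chi|F-\kappa|\zeta^*\big]&\le\sqrt\kappa\,\big(\E_z[F(\zeta^*)^2]\big)^{1/2}+C\kappa .
\end{align*}
Thus
\[
|\nabla\tilde v_k|^2\le C\tilde v_k\Big(L^2h^{-1}\E_z|r_{k-1}(X_1)-\tilde r_k(X_0)|^2+\E_z[F(\zeta^*)^2]+\tilde v_k\Big).
\]
We integrate the expression in parentheses against $\pi$. The first term is handled by \eqref{e.hell} and \eqref{e.trunc}. The other two are handled by \eqref{e.mass}, because $\zeta^*$ does not depend on $y$. It follows that $\tilde r_k(\cdot,z)\in H^1(\R^m)$ and that, for $k\ge1$,
\begin{equation}\label{e.gv}
h\|\nabla\tilde r_k\|^2\le CL^2(e_{k-1}+h).
\end{equation}

\smallskip\noindent\emph{Step 5: Estimating $I_k$.}
Fix $1\le k\le N-2$ and write
\[
r=\tilde r_k,\qquad u=\tilde u_{k+1},\qquad w=ru,\qquad\sigma_k=L^2(e_{k-1}+e_k+s_k+s_{k+1}+h).
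\]
By \eqref{e.mass} and \eqref{e.trunc}, replacing $v_k$ by $r^2$ and $u_{k+1}$ by $u$ changes $I_k$ by at most $Ch^4$. In the same way $\|r_ku_{k+1}-w\|^2\le Ch^4$. So \eqref{e.hell} and \eqref{e.prod} give
\begin{equation}\label{e.en}
\|r(X_1)-r(X_0)\|_{T_k}^2+\|w(X_1)-w(X_0)\|_{T_k}^2\le C\sigma_k .
\end{equation}
Since $r\le r_k$, we have $\|r\nabla u\|\le\|r_{k+1}\nabla u\|+\|\nabla u\|_\infty\|r_{k+1}-r_k\|$. Hence \eqref{e.hell}, \eqref{e.gu} and \eqref{e.gv} give
\begin{equation}\label{e.gr}
h\big(\|\nabla r\|^2+\|\nabla w\|^2\big)\le C\sigma_k .
\end{equation}

We now couple the two steps. Under the measure $dy\otimes\PP$, consider the three points
\[
(y,Z_0),\qquad(\Phi_k(\omega^0,y),Z_h),\qquad(\Phi_k'(\omega^0,y),Z_h).
\]
Denote the values of a function $g$ at these points by $g^{\mathsf o}$, $g^{\mathsf a}$ and $g^{\mathsf b}$. By symmetry,
\[
\int\big((r^{\mathsf a})^2-(r^{\mathsf o})^2\big)(u^{\mathsf a}-u^{\mathsf o})=2\langle r^2,(1-T_{\Phi_k})u\rangle,
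\]
and similarly for $\Phi_k'$. Subtracting, we obtain $2\langle r^2,(T_{\Phi_k}-T_{\Phi_k'})u\rangle=\int J$, where
\[
J=\big((r^{\mathsf b})^2-(r^{\mathsf a})^2\big)(u^{\mathsf b}-u^{\mathsf o})+\big((r^{\mathsf a})^2-(r^{\mathsf o})^2\big)(u^{\mathsf b}-u^{\mathsf a}).
\]
Since $\int r^2dy\le1$ and $|u|\le1$, the set $\{\omega^0\notin G\}$ contributes at most $Ch^4$. On its complement we introduce
\[
P=|r^{\mathsf a}-r^{\mathsf o}|+|w^{\mathsf a}-w^{\mathsf o}|,\qquad Q=|r^{\mathsf b}-r^{\mathsf a}|+|w^{\mathsf b}-w^{\mathsf a}| .
\]
The identity $r^{\mathsf a}(u^{\mathsf a}-u^{\mathsf o})=w^{\mathsf a}-w^{\mathsf o}-(r^{\mathsf a}-r^{\mathsf o})u^{\mathsf o}$ shows that $r^{\mathsf a}|u^{\mathsf a}-u^{\mathsf o}|\le P$. Likewise $r^{\mathsf a}|u^{\mathsf b}-u^{\mathsf a}|\le Q$. Using $r^{\mathsf b}+r^{\mathsf a}\le2r^{\mathsf a}+Q$ and $r^{\mathsf a}+r^{\mathsf o}\le2r^{\mathsf a}+P$, we get
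\[
|J|\le4PQ+4Q^2+P^2|u^{\mathsf b}-u^{\mathsf a}| .
\]
Because $\tau\le\frac12$, inequality \eqref{e.en} implies $\int P^2\le C\sigma_k$. On $\{\omega^0\in G\}$ the two steps differ by at most $\ep h^{1/2}$. There \eqref{e.gu} gives $|u^{\mathsf b}-u^{\mathsf a}|\le CL\ep$. Finally, Lemma \ref{l.max}, applied for each realization of the noise, and \eqref{e.gr} give $\int Q^2\1_{\{\omega^0\in G\}}\le C\ep^2\sigma_k$. Therefore
\[
|I_k|\le CL\ep\,\sigma_k+Ch^4 .
\]
By \eqref{e.budget} we have $\sum_k\sigma_k\le CL^3$. Inserting these bounds into \eqref{e.theta} and integrating in $\tau$ proves the theorem.
\end{proof}

\section{Weak convergence}\label{s.weak}

Until Section \ref{s.sharp} we fix $\gamma\in(\gamma_H,1)$, and $\alpha,\beta,q$ as in Theorem \ref{t.main}(iii). Note that $\beta>\frac14$ and $\alpha<\beta$. The point of the next two subsections is that their constants depend on a smooth $V$ only through $\gamma$ and $\Lambda$.

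\subsection{Uniform estimates for smooth coefficients}
Let $V\in\cv(\gamma,\Lambda)$. The fields $V^{[n]}$ are divergence free and satisfy
\begin{equation}\label{e.moll}
\|V^{[n]}-V\|_\infty\le\Lambda n^{-\beta\gamma},\qquad\|\partial^lV^{[n]}\|_\infty\le C_l\,n^{\beta(l-\gamma)}\quad\text{for }l\ge1 .
\end{equation}
For $U\in C_b^\infty$ we define three steps, which solve the equation along a linear interpolation of $x$ with one, two and four pieces:
\begin{gather*}
\Phi^{U,1}=e^{U(\omega_1+\omega_2+\omega_3+\omega_4)},\qquad\Phi^{U,2}=e^{U(\omega_3+\omega_4)}\circ e^{U(\omega_1+\omega_2)},\\
\Phi^{U,4}=e^{U\omega_4}\circ e^{U\omega_3}\circ e^{U\omega_2}\circ e^{U\omega_1}.
\end{gather*}

\begin{lemma}\label{l.flow}
Fix $M>0$ and put $\ep_h=h^{\beta(1+\gamma)-1/2}$. Consider the divergence free $U\in C_b^\infty$ such that
\[
\|U-V\|_\infty+h^\beta\|\partial U\|_\infty+h^{2\beta}\|\partial^2U\|_\infty\le Mh^{\beta\gamma}.
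\]
For small $h$, all the steps $\Phi^{U,i}$ are regular, and those with $i\in\{2,4\}$ are reversible. Any two of them, possibly with different $U$ and $i$, are $C\ep_h$-close. The constants depend on $V$ and $U$ only through $\Lambda$ and $M$.
\end{lemma}

\begin{proof}
Reversibility holds with $\psi_{\omega_1,\omega_2}=e^{U(\omega_1+\omega_2)}$ for $i=2$, and with $\psi_{\omega_1,\omega_2}=e^{U\omega_2}\circ e^{U\omega_1}$ for $i=4$.

On $G$ we have $|\omega|\le h^\beta$ for small $h$. The trajectory issued from $y$ thus stays within distance $Ch^\beta$ of $y$, and along it $|U-V(y)|\le Ch^{\beta\gamma}$. In the variational equations, the linear coefficient has integral at most $C\|\partial U\|_\infty|\omega|\le Ch^{\beta\gamma}$. The source terms for the second derivatives are bounded by $C(\|\partial^2U\|_\infty|\omega|+\|\partial U\|_\infty)$. By Gronwall's lemma, $\Phi=\Phi^{U,i}$ satisfies
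\begin{gather*}
\Big|\Phi-y-V(y)\sum_j\omega_j\Big|\le Ch^{\beta(1+\gamma)},\\
|\partial_y\Phi-I|+\max_j|\partial_{\omega_j}\Phi-V(y)|\le Ch^{\beta\gamma},\qquad|\partial^2\Phi|\le Ch^{\beta(\gamma-1)}.
\end{gather*}
Since $\beta<\frac12$ and $V$ is elliptic, the remaining claims follow.
\end{proof}

Let $\bar y^n$ be the Wong--Zakai scheme with mollified coefficients:
\[
\bar y^n_0=a,\qquad\bar y^n_{t_{k+1}}=e^{V^{[n]}\delta x_{t_kt_{k+1}}}(\bar y^n_{t_k}).
\]

\begin{prop}\label{p.unif}
Let $V,V'\in\cv^\infty(\gamma,\Lambda)$, and let $y,y'$ be the solutions with data $(a,V)$ and $(a',V')$. Let $s=t_k$ with $1\le k\le n$.

\noindent\textup{(a)} We have $\dtv\big((\bar y^n_s,\theta_sx),(y_s,\theta_sx)\big)\le Cn^{-\alpha}$.

\noindent\textup{(b)} If $k$ is even, $|a-a'|\le n^{-\beta(1+\gamma)}$ and $\|V-V'\|_\infty\le n^{-\beta\gamma}$, then
\[
\dtv\big((y_s,\theta_sx),(y'_s,\theta_sx)\big)\le Cn^{-\alpha}.
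\]
For even $k$, both statements also hold for time dependent coefficients which are constant in time on each interval $[t_{2i},t_{2i+2})$ and satisfy the assumptions there.
\end{prop}

\begin{proof}
We may assume that $n$ is large. Suppose first that $k$ is even, and take $h=2/n$. Over one cell, $\bar y^n$ performs the step $\Phi^{V^{[n]},2}$ and $\bar y^{2n}$ performs the step $\Phi^{V^{[2n]},4}$. By \eqref{e.moll}, Lemma \ref{l.flow} and Theorem \ref{t.comp},
\begin{equation}\label{e.double}
\dtv\big((\bar y^n_s,\theta_sx),(\bar y^{2n}_s,\theta_sx)\big)\le C\ep_hL^4\le Cn^{-\alpha}.
\end{equation}
If $k$ is odd, we use \eqref{e.double} at time $t_{k-1}$. Then Lemma \ref{l.one}, with $h=1/n$, lets us replace the last step $\Phi^{V^{[n]},1}$ by $\Phi^{V^{[2n]},2}$. So the bound $Cn^{-\alpha}$ holds for all $k$. We sum it along $n,2n,4n,\dots$. Since $V$ is smooth, (R2) gives $\bar y_s^{2^jn}\to y_s$ in probability. Lower semicontinuity of $\dtv$ yields (a).

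For (b), take $h=2/n$ again. The field $(V')^{[n]}$ satisfies the assumption of Lemma \ref{l.flow} relative to $V$, and $|a-a'|\le\ep_hh^{1/2}$. Theorem \ref{t.comp} therefore compares the two Wong--Zakai schemes, and (a) concludes. The time dependent case is identical, because Theorem \ref{t.comp} allows the steps to vary from cell to cell.
\end{proof}

\subsection{Tightness}
In this subsection $V\in\cv^\infty(\gamma,\Lambda)$. Let $\QQ$ be the $\sigma$-finite measure under which $y_0$ is distributed according to Lebesgue measure, independently of $W$, and $y$ solves \eqref{e.sde}. Then $\QQ$ is invariant under time reversal:
\begin{equation}\label{e.rev}
(y_{1-t},Z_{1-t},x_{1-t}-x_1)_t\quad\text{and}\quad(y_t,Z_t,x_t)_t\quad\text{have the same distribution,}
\end{equation}
where $t$ runs through the dyadic points of $[0,1]$. Indeed, for the equations driven by the dyadic linear interpolations of $x$, this follows from volume preservation and Lemma \ref{l.lift}(b). We pass to the limit by (R2) and dominated convergence, using bounded continuous test functions with compact support in $(y_0,y_1)$.

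Let $\Delta=2^{-j}$. We say that a family of the form
\[
\phi_u=\phi\big(y_u,\,y_{u+\Delta/2},\,y_{u+\Delta},\,\delta x_{u,u+\Delta/2},\,\delta x_{u+\Delta/2,u+\Delta}\big),\qquad u\in\cd_j\cap[0,1),
\]
is \emph{odd} if $\phi(y'',y',y,-\omega_2,-\omega_1)=-\phi(y,y',y'',\omega_1,\omega_2)$. Sums of odd terms concentrate like martingales. The next lemma is a discrete form of the estimates in \cite{LZ,Ta}.

\begin{lemma}\label{l.lz}
Let $(\phi_u)$ be real valued and odd, with $|\phi|\le\eta$. For every ball $B$, all $s<t$ in $\cd_j$ and all $\lambda\ge2$,
\[
\QQ\Big(y_0\in B,\ y_1\in B,\ \Big|\sum_{u\in\cd_j\cap[s,t)}\phi_u\Big|>\lambda\eta\sqrt{(t-s)/\Delta}\Big)\le4|B|e^{-\lambda^2/32}.
\]
\end{lemma}

\begin{proof}
Put $X_u=(y_u,Z_u)$. By (R1) and Lemma \ref{l.lift}(a), the conditional mean of $\phi_u$ given $y_0$ and $\cf_u$ is $\bar\phi(X_u)$, for a function $\bar\phi$ which is bounded by $\eta$ and does not depend on $u$. With sums over $u\in\cd_j\cap[s,t)$, set
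\[
M=\sum_u\big(\phi_u-\bar\phi(X_u)\big),\qquad\check M=\sum_u\big(-\phi_u-\bar\phi(X_{u+\Delta})\big).
\]
Then $2\sum_u\phi_u=M-\check M+\bar\phi(X_s)-\bar\phi(X_t)$. So on the event in question, $|M|$ or $|\check M|$ exceeds $\frac12\lambda\eta\sqrt{(t-s)/\Delta}$.

Given $y_0$, the variable $M$ is a sum of martingale differences bounded by $2\eta$. By Azuma's inequality, the first possibility together with $y_0\in B$ has measure at most $2|B|e^{-\lambda^2/32}$. Since $\phi$ is odd, $\check M$ is the sum $M$ for the reversed process on $[1-t,1-s]$. By \eqref{e.rev}, the second possibility together with $y_1\in B$ obeys the same bound.
\end{proof}

Recall the sums \eqref{e.trap}. For $\sigma\in[0,1)$ define
\[
\cn_\sigma=\sup_{\sigma\le s<t\le1}\frac{|\delta y_{st}|}{(t-s)^\beta}+\sup_{j\ge0}\ \sup_{s,t\in\cd_j,\ \sigma\le s<t}2^{j\alpha}\big|\delta y_{st}-A^j_{st}\big| .
\]

\begin{prop}\label{p.tight}
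For every $\nu>0$, every initial point $a$ and every $i\ge1$,
\[
\PP\big(\cn_{2^{-i}}>2^{i\nu}\big)\le C_\nu2^{-i\alpha}.
\]
\end{prop}

\begin{proof}
\noindent\emph{Step 1: Two odd families.}
Let $\QQ_a$ be the restriction of $\QQ$ to $\{|y_0-a|\le1\}$. Put $\kappa=(1-\gamma)/3$, let $R$ be large, and set $\eta_j=C_0R^{\gamma+\kappa}2^{-j\beta(1+\gamma)}$. For $u\in\cd_j\cap[0,1)$ write $u'=u+2^{-j-1}$ and $u''=u+2^{-j}$. The families
\[
\phi^j_u=A^{j+1}_{uu''}-A^j_{uu''},\qquad\hat\phi^j_u=\delta y_{uu''}-A^j_{uu''}
\]
are odd. They remain odd if we set them to zero whenever their norm exceeds $\eta_j$.

Apply Lemma \ref{l.lz} to each coordinate of these truncated families. We take $\lambda=R^\kappa(j+1)$, and for $B$ the ball of center $a$ and radius $2R+1$. We then take a union over $j$ and over the at most $4^j$ pairs $s<t$ in $\cd_j$, and add the event $\{\|x\|_\beta>R^\kappa\}$. This produces a set $\Omega_R$ such that
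\begin{equation}\label{e.omega}
\QQ_a(\Omega_R)\le C_pR^{-p}\qquad\text{for every }p\ge1 .
\end{equation}
On $\{\|y\|_\beta\le2R\}\setminus\Omega_R$, every sum of a truncated family over $\cd_j\cap[s,t)$ is bounded by
\begin{equation}\label{e.sum}
CR^\kappa(j+1)\,\eta_j\,2^{j/2}(t-s)^{1/2}\le CR^{1-\kappa}2^{-j\alpha}(t-s)^{1/2}.
\end{equation}
Here we used $\gamma+2\kappa=1-\kappa$ and \eqref{e.param}.

\smallskip\noindent\emph{Step 2: Estimate under $\QQ_a$.}
We stay on $\{\|y\|_\beta\le2R\}\setminus\Omega_R$. A direct computation gives
\[
2\phi^j_u=\big(V(y_{u'})-V(y_u)\big)\delta x_{u'u''}-\big(V(y_{u''})-V(y_{u'})\big)\delta x_{uu'} .
\]
So $|\phi^j_u|\le\eta_j$ for all $j$ and $u$, if $C_0$ is large enough in terms of $\Lambda$. By (R1) and the smoothness of $V$, we also have $\max_u|\hat\phi^j_u|=O(2^{-2j\beta})$ with a random constant. As $\gamma<1$, this is less than $\eta_j$ for all large $j$.

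Hence \eqref{e.sum} bounds $|A^{j+1}_{st}-A^j_{st}|$ for every $j$, and it bounds $|\delta y_{st}-A^j_{st}|$ for all large $j$. In particular $A^j_{st}\to\delta y_{st}$. Summing the first bound over the levels, we get for all $j$ and all $s<t$ in $\cd_j$
\[
|\delta y_{st}-A^j_{st}|\le CR^{1-\kappa}2^{-j\alpha}(t-s)^{1/2}.
\]
For $t-s=2^{-j}$ we have $|A^j_{st}|\le\Lambda R^\kappa2^{-j\beta}$, so that $|\delta y_{st}|\le CR^{1-\kappa}2^{-j\beta}$. Dyadic chaining gives $\|y\|_\beta\le CR^{1-\kappa}$. Thus $\cn_0\le CR^{1-\kappa}\le R$.

We have shown that $\{\|y\|_\beta\le2R,\ \cn_0>R\}\subset\Omega_R$, up to a null set. Since $\|y\|_\beta$ is finite and at most $\cn_0$, it follows that $\{\cn_0>R\}\subset\bigcup_{l\ge0}\Omega_{2^lR}$. By \eqref{e.omega},
\begin{equation}\label{e.tail}
\QQ_a(\cn_0>R)\le C_pR^{-p}.
\end{equation}

\smallskip\noindent\emph{Step 3: A fixed initial point.}
Let $n=2^{i+1}$ and $\sigma=t_2=2^{-i}$. By (R1), $\cn_\sigma$ is a measurable function of $(y_\sigma,\theta_\sigma x)$. Proposition \ref{p.unif}(b) shows that its law changes by at most $Cn^{-\alpha}$ when $a$ is replaced by any $a'$ with $|a'-a|\le1/n$. Averaging over such $a'$ gives
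\[
\PP(\cn_\sigma>R)\le Cn^{-\alpha}+Cn^m\,\QQ_a(\cn_0>R).
\]
Now take $R=2^{i\nu}$, and use \eqref{e.tail} with $p\nu\ge m+\alpha$.
\end{proof}

\subsection{Construction of the solution and convergence of the scheme}

\begin{proof}[Proof of Theorem \ref{t.main}]
Let $(a^{(k)},V^{(k)})$ be as in item (i).

\smallskip\noindent\emph{Step 1: Compactness.}
Fix $\nu\in(0,\alpha)$. Suppose that a continuous path $y$ has $\beta$-H\"older seminorm at most $2^{i\nu}$ on $[2^{-i},1]$ for all $i\ge i_0$. Summing over the intervals $[2^{-i},2^{-i+1}]$ gives $|\delta y_{0t}|\le Ct^{\beta-\nu}$. Treating the cases $s\ge t/2$ and $s<t/2$ separately, we get $|\delta y_{st}|\le C(t-s)^{\beta-\nu}$ on $[0,1]$, where $C$ depends on $i_0$.

By Proposition \ref{p.tight}, each $y^{(k)}$ has this property with probability at least $1-C2^{-i_0\alpha}$. So the sequence $(y^{(k)},x)$ is tight.

\smallskip\noindent\emph{Step 2: Finite dimensional distributions.}
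Let $s_1,\dots,s_J$ be dyadic times. We record the values at these times in a larger equation of the same type. Let $\tilde x$ be an independent fBm of dimension $J(m+d)$. For each $i$, stack the matrices $\1_{\{t<s_i\}}V^{(k)}(y)$ and $\1_{\{t<s_i\}}I_d$, and call $B_t^{(k)}(y)$ the resulting $J(m+d)\times d$ matrix. Consider the equation for $(y,\tilde y)$ driven by $(x,\tilde x)$, with initial point $(a^{(k)},0)$ and coefficient
\[
\begin{pmatrix}V^{(k)}(y)&0\\ B_t^{(k)}(y)&I\end{pmatrix}.
\]
This matrix is uniformly elliptic. Its columns are divergence free, since it does not depend on $\tilde y$. So at each time it belongs to a class $\cv^\infty(\gamma,\tilde\Lambda)$ which does not depend on $k$. Moreover
\[
\tilde y_1^{(k)}=\big(y^{(k)}_{s_i}-a^{(k)},\,x_{s_i}\big)_{i\le J}+\tilde x_1 .
\]
Proposition \ref{p.unif}(b), with $n$ a large power of $2$, shows that the laws of $\tilde y_1^{(k)}$ form a Cauchy sequence in total variation. The vector $\tilde x_1$ is independent of the first term, and its characteristic function does not vanish. Hence the characteristic functions of $(y^{(k)}_{s_i},x_{s_i})_{i\le J}$ converge.

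Together with Step 1, this proves that $(y^{(k)},x)$ converges in law. Interlacing two admissible sequences shows that the limit does not depend on the sequence. This proves (i).

\smallskip\noindent\emph{Step 3: Properties of the limit.}
The functional $\cn_\sigma$ is lower semicontinuous in $(V,y,x)$ for uniform convergence. Therefore Proposition \ref{p.tight} holds under $\PP^{a,V}$. By the Borel--Cantelli lemma, almost surely $\cn_{2^{-j}}\le2^{j\nu}$ for all large $j$. As $\beta$ can be taken close to $H$ and $\nu$ close to $0$, Step 1 gives the H\"older regularity. Furthermore,
\[
\max_{t\in\cd_j}|y_t-a-A^j_{0t}|\le|\delta y_{0,2^{-j}}|+\Lambda|x_{2^{-j}}|+2^{-j\alpha}\cn_{2^{-j}}\longrightarrow0 .
\]
Finally, let $g$ be bounded and continuous, and let $F$ be bounded and measurable. Since $y^{(k)}$ is adapted to $x$,
\[
\E\Big[g\big(y^{(k)}|_{[0,t]}\big)\Big(F(x)-\E\big[F(x)\,\big|\,x|_{[0,t]}\big]\Big)\Big]=0 .
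\]
The law of $x$ does not depend on $k$, so the second factor can be approximated in $L^1$ by bounded continuous functions of $x$, uniformly in $k$. The identity thus passes to the limit, and (ii) is proved.

\smallskip\noindent\emph{Step 4: Rates.}
Let $V^{(k)}$ now be mollifications of $V$, which eventually belong to $\cv^\infty(\gamma,2\Lambda)$. For fixed $n$, the Wong--Zakai scheme for $V^{(k)}$ converges almost surely to the one for $V$. Proposition \ref{p.unif}(a), item (i) and lower semicontinuity give
\begin{equation}\label{e.wz}
\dtv(\bar y^n_1,y_1)\le Cn^{-\alpha}.
\end{equation}
In the same way, mollifying $V$ and $V'$ with the same kernels, Proposition \ref{p.unif}(b) at time $s=1$ extends to $\cv(\gamma,\Lambda)$. Item (iv) follows by choosing the largest even $n$ such that $|a-a'|^{1/(1+\gamma)}+\|V-V'\|_\infty^{1/\gamma}\le n^{-H}$. If there is no largest such $n$, the claim is trivial.

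It remains to compare \eqref{e.euler} with $\bar y^n$, and we may assume that $n$ is large. Take $h=1/n$. The step $\Psi$ of the scheme \eqref{e.euler} is the Taylor polynomial of order $q$ in $\omega$ of $\Phi=\Phi^{V^{[n]},1}$. We measure $y$, $\omega$ and the values of these maps in units of $h^\beta$. By \eqref{e.moll}, the rescaled vector fields are bounded in every $C_b^l$, uniformly in $n$. On $G$, the rescaled $\omega$ has norm at most $2Lh^{H-\beta}$. By Taylor's formula and \eqref{e.param}, the rescaled difference $\Psi-\Phi$ and its first two derivatives are bounded there by
\[
C(Lh^{H-\beta})^{q-1}\le Ch^2 .
\]
In the original variables, $\Psi$ is therefore regular and $Ch^{3/2}$-close to $\Phi$. Applying Lemma \ref{l.one} $n$ times gives $\dtv(y_1^n,\bar y_1^n)\le Cn^{-1/2}$. Since $\alpha<\frac12$, this and \eqref{e.wz} prove (iii).
\end{proof}

\subsection{Failure at the critical exponent}\label{s.sharp}
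The obstruction is a divergence of variance, like the one found in \cite{CQ} for the L\'evy area at $H=\frac14$. Here it is produced by a shear flow.

\begin{proof}[Proof of Theorem \ref{t.sharp}]
Let $\gamma=\gamma_H$, so that $2H\gamma=1-2H$. For a phase $\vartheta\in[0,2\pi]$ to be chosen in terms of $k$, set
\[
g_k(r)=\sum_{j=1}^k2^{-j\gamma}\cos\big(2^j(r+\vartheta)\big),\qquad V^{(k)}(y)=\begin{pmatrix}1&0\\0&1+k^{-1/4}g_k(y^1)\end{pmatrix}.
\]
The columns of $V^{(k)}$ are divergence free. Uniformly in $k$ and $\vartheta$, we have $|g_k|\le C$ and
\begin{equation}\label{e.weier}
|g_k(r)-g_k(r')|\le C\min\big(|r-r'|^\gamma,\ 2^{k(1-\gamma)}|r-r'|\big).
\end{equation}
In particular $V^{(k)}\to I$ in $C_b^\gamma$. Define
\[
Q_k=\int_0^1\!\!\int_0^1\big|g_k(x^1_t)-g_k(x^1_s)\big|^2|t-s|^{2H-2}\,ds\,dt .
\]
By \eqref{e.weier} and Minkowski's inequality, with the integral split at $u=2^{-k/H}$,
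\[
\|Q_k\|_{L^2(\Omega)}\le C\int_0^1\min\big(u^{-1},\ 4^{k(1-\gamma)}u^{4H-2}\big)\,du\le Ck .
\]
On the other hand, by orthogonality, the average of $\E Q_k$ over $\vartheta$ equals
\[
\sum_{j=1}^k4^{-j\gamma}\int_0^1\!\!\int_0^1\Big(1-e^{-4^j|t-s|^{2H}/2}\Big)|t-s|^{2H-2}\,ds\,dt .
\]
Restricting the $j$th integral to $\frac122^{-j/H}\le|t-s|\le2^{-j/H}$ shows that each term is at least $c$. We choose $\vartheta$ such that $\E Q_k\ge ck$. The Paley--Zygmund inequality then gives $\PP(Q_k\ge ck/2)\ge c'>0$ for all $k$.

For a step function $\phi$ vanishing outside $[0,1]$, one has
\begin{equation}\label{e.var}
\E\Big(\int\phi\,dx^2\Big)^2=\frac{H(1-2H)}2\iint_{\R^2}|\phi(t)-\phi(s)|^2|t-s|^{2H-2}\,ds\,dt .
\end{equation}
This is checked directly for the indicator of an interval, and follows in general by polarization. Let $Y_k$ be the second coordinate of $y_1^{(k)}$. By (R2), $Y_k$ is the limit in probability of integrals $\int\phi_n\,dx^2$. The step functions $\phi_n$ depend only on $x^1$, and converge pointwise on $(0,1)$ to $1+k^{-1/4}g_k(x^1)$. Conditioning on $x^1$, and using \eqref{e.var} and Fatou's lemma, we obtain
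\[
\E e^{i\lambda Y_k}\le\E\exp\big(-c\lambda^2k^{-1/2}Q_k\big).
\]
Hence $\limsup_k\E e^{i\lambda Y_k}\le1-c'$ for every $\lambda\ne0$. The characteristic functions of a tight sequence are equicontinuous at $0$, so no subsequence of $(Y_k)$ is tight.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BT} V. Bally and D. Talay. The law of the Euler scheme for stochastic differential equations I. \emph{Probab. Theory Related Fields} 104 (1996), 43--60.

\bibitem{CC} P. Carmona and L. Coutin. Fractional Brownian motion and the Markov property. \emph{Electron. Comm. Probab.} 3 (1998), 95--107.

\bibitem{CLL} T. Cass, C. Litterer and T. Lyons. Integrability and tail estimates for Gaussian rough differential equations. \emph{Ann. Probab.} 41 (2013), 3026--3050.

\bibitem{CHQZ} Z.-Q. Chen, Y. Hu, Z. Qian and W. Zheng. Stability and approximations of symmetric diffusion semigroups and kernels. \emph{J. Funct. Anal.} 152 (1998), 255--280.

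\bibitem{CQ} L. Coutin and Z. Qian. Stochastic analysis, rough path analysis and fractional Brownian motions. \emph{Probab. Theory Related Fields} 122 (2002), 108--140.

\bibitem{CDL} G. Crippa and C. De Lellis. Estimates and regularity results for the DiPerna--Lions flow. \emph{J. Reine Angew. Math.} 616 (2008), 15--46.

\bibitem{CHLN} D. Crisan, D. Holm, J.-M. Leahy and T. Nilssen. Variational principles for fluid dynamics on rough paths. \emph{Adv. Math.} 404 (2022).

\bibitem{DGLL} K. Dareiotis, M. Gerencs\'er, K. L\^e and C. Ling. Regularisation by Gaussian rough path lifts of fractional Brownian motions. arXiv:2412.01645.

\bibitem{D} A. M. Davie. Differential equations driven by rough paths: an approach via discrete approximation. \emph{Appl. Math. Res. Express} (2008).

\bibitem{DNT} A. Deya, A. Neuenkirch and S. Tindel. A Milstein-type scheme without L\'evy area terms for SDEs driven by fractional Brownian motion. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 48 (2012), 518--550.

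\bibitem{FR} P. Friz and S. Riedel. Convergence rates for the full Gaussian rough paths. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 50 (2014), 154--194.

\bibitem{FV} P. Friz and N. Victoir. \emph{Multidimensional Stochastic Processes as Rough Paths}. Cambridge University Press, 2010.

\bibitem{Ha} P. Haj{\l}asz. Sobolev spaces on an arbitrary metric space. \emph{Potential Anal.} 5 (1996), 403--415.

\bibitem{JNO} P. Jorgensen, K.-H. Neeb and G. \'Olafsson. Reflection negative kernels and fractional Brownian motion. arXiv:1805.02593.

\bibitem{Le} K. L\^e. A stochastic sewing lemma and applications. \emph{Electron. J. Probab.} 25 (2020).

\bibitem{LLT} J. A. Le\'on, Y. Liu and S. Tindel. Euler scheme for SDEs driven by fractional Brownian motions: integrability and convergence in law. arXiv preprint, July 2023.

\bibitem{LT} Y. Liu and S. Tindel. First-order Euler scheme for SDEs driven by fractional Brownian motions: the rough case. \emph{Ann. Appl. Probab.} 29 (2019), 758--826.

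\bibitem{LZ} T. Lyons and W. Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. \emph{Ast\'erisque} 157--158 (1988), 249--271.

\bibitem{MM} T. Matsuda and A. Mayorcas. Pathwise uniqueness for multiplicative Young and rough differential equations driven by fractional Brownian motion. arXiv:2312.06473.

\bibitem{MP} T. Matsuda and N. Perkowski. An extension of the stochastic sewing lemma and applications to fractional stochastic calculus. arXiv:2206.01686.

\bibitem{Nash} J. Nash. Continuity of solutions of parabolic and elliptic equations. \emph{Amer. J. Math.} 80 (1958), 931--954.

\bibitem{Ta} M. Takeda. On a martingale method for symmetric diffusion processes and its applications. \emph{Osaka J. Math.} 26 (1989), 605--623.

\end{thebibliography}

\end{document}
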